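\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\pf{{\medskip\noindent {\bf Proof. }}}
\def\qed{{\hfill $\Box$ \bigskip}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\sA{{\cal A}}
\def\sC{{\cal C}}
\def\sH{{\cal H}}
\def\sM{{\cal M}}
\def\sT{{\cal T}}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Capa}{Cap}

\begin{document}
\allowdisplaybreaks

\title{\Large \bf Two-sided estimates for the transition densities of stable-like processes in open sets with fractal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we determine the possible boundary decay rates in two-sided Dirichlet heat kernel estimates for symmetric $\alpha$-stable-like processes in $\R^d$, $d>\alpha$. In $C^{1,\eta}$ open sets the rate is known to be $\alpha/2$. We show that a rate $\gamma>0$ occurs in some open set if and only if $\gamma\le\alpha/2$. The boundary of such a set has dimension at most $d-\alpha+\gamma$, and this bound is sharp for every $\gamma$. In particular, the classical estimate holds in open sets whose boundary has dimension arbitrarily close to $d-\alpha/2$.

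The main step is a variational construction, for every $\sigma\in(d-\alpha,d-\alpha/2)$, of an Ahlfors $\sigma$-regular set whose Riesz equilibrium measure is comparable to Hausdorff measure. It also applies to classical harmonic measure. We obtain $\sigma$-regular sets in $\R^d$ on which harmonic measure is comparable to Hausdorff measure for every $\sigma\in(d-2,d-1)$, and such sets inside a hyperplane for every $\sigma\in(d-2,d-3/2)$. The latter shows that the threshold in Tolsa's dimension drop theorem is sharp.
\end{abstract}

\section{Introduction}

Markov processes with jumps are the probabilistic counterparts of nonlocal operators. When such a process is killed outside an open set, its transition density is the Dirichlet heat kernel of the operator. The rate at which this kernel vanishes at the boundary governs the Green function, the eigenfunctions and the survival probability. In smooth open sets this rate is well understood. Here we ask which rates are possible in general, and how irregular a set with a given rate can be.

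We write $a\wedge b:=\min\{a,b\}$, and $f\asymp g$ means that $c^{-1}g\le f\le cg$ for some constant $c$. The open and closed balls are denoted by $B(x,r)$ and $\overline B(x,r)$, and $\lambda B$ is the ball concentric with $B$ whose radius is $\lambda$ times that of $B$. We put $d_F(x):=\dist(x,F)$ for a closed set $F$, and $\delta_D:=d_{D^c}$ for an open set $D$. A compact set $K$ is called {\it $\sigma$-regular} if it is the support of a measure $\mu$ such that
\begin{equation}\label{e:reg}
\mu(B(x,r))\asymp r^\sigma,\qquad x\in K,\ 0<r\le1.
\end{equation}
In that case $K$ has Hausdorff dimension $\sigma$, and $\mu$ is comparable to the Hausdorff measure $\sH^\sigma|_K$.

The basic example of a jump process is the rotationally symmetric $\alpha$-stable process, $\alpha\in(0,2)$, with generator $\Delta^{\alpha/2}$. Chen, Kim and Song \cite{CKS} proved that its Dirichlet heat kernel in a $C^{1,1}$ open set is comparable, for bounded times, to the free kernel multiplied by a factor $1\wedge(\delta_D^{\alpha/2}/\sqrt t)$ in each space variable. Kim and Kim \cite{KK} extended this to variable coefficients and to $C^{1,\eta}$ open sets with $\eta>\alpha/2$.

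The smoothness has since been lowered in a series of papers; see \cite{SWW,KW,Gr,GR} for heat kernel, Green function and boundary regularity estimates. Cho and Song \cite{CS1,CS2} reached $C^{1,{\rm Dini}}$ open sets and showed that the Dini condition on the modulus of continuity is optimal. In Lipschitz sets an averaged form of the rate $\alpha/2$ survives \cite{CFR}. In fat open sets the kernel factorizes through survival probabilities \cite{BGR,CKSV,CS1}, but these need not behave like a power of $\delta_D$. Other powers have been obtained by adding a critical killing potential \cite{CKSV}, or by removing a set such as a hyperplane when $\alpha>1$.

These results may suggest that an exact power rate requires a nearly smooth boundary. We show that it does not. What the rate restricts is the dimension of the boundary, and we find the sharp restriction.

We work with the stable-like processes of \cite{KK}. Let $\alpha\in(0,2)$, and let $\kappa$ be a symmetric measurable function on $\R^d\times\R^d$ such that, for some $L\ge1$ and $\rho>\alpha/2$,
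\begin{equation}\label{e:kappa}
L^{-1}\le\kappa(x,y)\le L,\qquad |\kappa(x,y)-\kappa(x,x)|\le L|x-y|^\rho,\qquad x,y\in\R^d.
\end{equation}
Let $Y$ be the symmetric pure jump Hunt process with jumping kernel $J(x,y):=\kappa(x,y)|x-y|^{-d-\alpha}$. By \cite{CK}, its transition density satisfies
\begin{equation}\label{e:free}
p(t,x,y)\asymp q(t,x,y):=t^{-d/\alpha}\wedge t|x-y|^{-d-\alpha}.
\end{equation}
For an open set $D$, let $\tau_D$ be the first exit time from $D$, and let $p_D(t,x,y)$ be the transition density of the process killed at $\tau_D$. For $\gamma>0$, set
\[
\Psi_\gamma(t,x):=\Big(1\wedge\frac{\delta_D(x)}{t^{1/\alpha}}\Big)^{\gamma}.
\]

\begin{defn}
A nonempty open set $D\ne\R^d$ has decay rate $\gamma$ for $Y$ if, for every $T>0$,
\begin{equation}\label{e:HK}
p_D(t,x,y)\asymp\Psi_\gamma(t,x)\,\Psi_\gamma(t,y)\,q(t,x,y)\qquad\hbox{on }(0,T]\times D\times D.
\end{equation}
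\end{defn}

Thus \cite[Theorem 1.2]{KK} says that $C^{1,\eta}$ open sets with $\eta>\alpha/2$ have decay rate $\alpha/2$. Our main result is the following.

\begin{thm}\label{t:main}
Suppose that $\alpha\in(0,2)$ and $d>\alpha$.
\begin{description}
\item{\rm (1)} If $D$ has decay rate $\gamma$ for some $Y$ satisfying \eqref{e:kappa}, then $\gamma\le\alpha/2$, and every bounded subset of $\partial D$ has upper Minkowski dimension at most $d-\alpha+\gamma$.
\item{\rm (2)} For every $\gamma\in(0,\alpha/2)$ there is a $(d-\alpha+\gamma)$-regular compact set $K$ such that $\R^d\setminus K$ has decay rate $\gamma$ for every $Y$ satisfying \eqref{e:kappa}.
\item{\rm (3)} For every $\sigma\in(d-\alpha,d-\alpha/2)$ there is an open set $D$ with decay rate $\alpha/2$ for every $Y$ satisfying \eqref{e:kappa}, such that $\partial D$ is the union of a $\sigma$-regular compact set and at most countably many spheres. In particular, $\partial D$ has Hausdorff dimension $\sigma$ when $\sigma\ge d-1$.
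\end{description}
\end{thm}

The set of decay rates is therefore exactly $(0,\alpha/2]$. The supremum of the dimensions of the boundaries on which the estimate of \cite{CKS,KK} holds is exactly $d-\alpha/2$; we do not decide whether it is attained. The gap between $d-1$ and $d-\alpha/2$ is a nonlocal effect, and it closes as $\alpha\to2$.

Parts (2) and (3) rest on a theorem about equilibrium measures, in which $\alpha=2$ and $d=\alpha$ are allowed. Let $k(r):=r^{\alpha-d}$ if $d>\alpha$, and $k(r):=\log(1/r)$ if $d=\alpha$. The equilibrium measure $\mu_K$ of a compact set $K$ is the probability measure on $K$ that minimizes
\[
I(\mu):=\iint k(|x-y|)\,\mu(dx)\mu(dy).
\]

\begin{thm}\label{t:eq}
Suppose that $\alpha\in(0,2]$, $d\ge\alpha$ and $d-\alpha<\sigma<d-\alpha/2$. Then there is a compact set $K\subset\R^d$ whose equilibrium measure satisfies \eqref{e:reg}.
\end{thm}

The cases $\alpha=2$ and $\alpha=1$ are statements about classical harmonic measure. Let $\omega^x_K$ be the harmonic measure of $\R^d\setminus K$ with pole at $x$.

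\begin{cor}\label{c:harm}
Suppose that $d\ge2$ and $d-2<\sigma<d-1$. Then there is a $\sigma$-regular compact set $K\subset\R^d$ such that, for each $x\notin K$,
\[
\omega_K^x\asymp\sH^\sigma|_K .
\]
If $\sigma<d-3/2$, then $K$ can be taken inside a hyperplane.
\end{cor}

Since the work of Carleson \cite{Ca} and Volberg \cite{Vo} on self-similar Cantor sets, harmonic measure was expected to have smaller dimension than a regular fractal carrying it. Azzam \cite{Az} proved this for $d-1<\sigma<d$. Tolsa \cite{To} proved it for subsets of a hyperplane when $d-3/2\le\sigma<d-1$.

In the opposite direction, David and Mayboroda \cite{DM} obtained comparability with Hausdorff measure on a Cantor set by changing the operator. David, Jeznach and Julia \cite{DJJ} obtained it for the Laplacian on planar Cantor sets of small dimension (below $0.249$ for subsets of a line). Their work is the closest to ours. To our knowledge, the sharp thresholds were not known in any dimension. Corollary \ref{c:harm} reaches both of them. Its lower bound on $\sigma$ is necessary, because regular sets with $\sigma\le d-2$ are polar.

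The sets in \cite{DJJ} are obtained by adjusting a Cantor construction one generation at a time. Ours are minimizers. Moving a mass $r^\sigma$ across a ball of radius $r$ changes the energy by about $r^{2\sigma+\alpha-d}$. We cover a set by a nested family of balls, charge this amount for each ball of radius $r$, and minimize the sum of the energy and the charges. Adding balls then gives the upper bound in \eqref{e:reg}, and removing balls gives the lower bound. Comparisons of this kind go back to Alt and Caffarelli \cite{AC}, and are used for the optimal compliance problem in \cite{CLLS}. What is specific to our problem is the multiscale penalty. It is important that it is built from round balls, since the decay exponent $\alpha/2$ outside a ball is what produces the sharp range of $\sigma$.

The paper is arranged as follows. Section 2 contains estimates for potentials. In Section 3, we prove Theorem \ref{t:eq} and Corollary \ref{c:harm}. In Section 4, a second variational problem raises the decay rate of the equilibrium potential from $\gamma$ to $\alpha/2$. Section 5 turns these results into exit time estimates for $Y$, and Section 6 contains the proof of Theorem \ref{t:main}. The passage from exit times to heat kernels follows \cite{CKS,KK}.

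The letters $c,c_1,c_2,\dots$ denote positive constants. Numbering starts afresh in each proof, and $c$ may change from line to line. Constants may depend on $d,\alpha,\sigma$, and in Sections 5 and 6 also on $L,\rho,D,T$. Dependence on an auxiliary parameter $M$ is indicated by writing $c(M)$.

\section{Preliminary estimates}

In this section and the next, $\alpha\in(0,2]$ and $d\ge\alpha$. Let $X$ be the process with generator $\Delta^{\alpha/2}$. All measures have compact support. We put $G\eta(x):=\int k(|x-y|)\eta(dy)$, and we say that a signed measure $\eta$ has finite energy if $I(|\eta|)<\infty$. For a compact set $F$, let $W(F)$ be the infimum of $I$ over the probability measures on $F$. We use the following classical facts; see \cite{La,BB}.

\begin{description}
\item{(P1)} $I(\eta)\ge0$ if $\eta$ has finite energy and total mass zero. On the probability measures on a fixed compact set, $I$ is weakly lower semicontinuous.
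\item{(P2)} If $W(F)<\infty$, then $\mu_F$ exists and is unique, and $G\mu_F\le W(F)$ on $\R^d$. Equality holds on $F$ outside a set that is null for every measure of finite energy.
\item{(P3)} For $\mu\ge0$, the function $G\mu$ is lower semicontinuous and $\Delta^{\alpha/2}G\mu=-c\mu$ in the sense of distributions. For a bounded open set $V$ and $x\in V$, we have $\E_x[G\mu(X_{\tau_V})]\le G\mu(x)$, with equality if $\overline V\cap\supp\mu=\emptyset$.
\end{description}

If $\eta$ is a signed measure on $F$ of finite energy and total mass one, then (P1) and (P2) give
\begin{equation}\label{e:signed}
I(\eta)=W(F)+I(\eta-\mu_F)\ge W(F).
\end{equation}
For the rest of this section we assume that $W(F)<\infty$, and we set
\[
h_F:=W(F)-G\mu_F .
\]
This function is nonnegative and upper semicontinuous, it is smooth off $F$, and
\begin{equation}\label{e:growth}
h_F(x)\le c(F)+\log(1+|x|).
\end{equation}

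Let $\varphi$ be the uniform density on $B(0,1)$ if $\alpha=2$. If $\alpha<2$, let $\varphi(z)$ be the average over $s\in(1/2,1)$ of the Poisson kernel $cs^\alpha(|z|^2-s^2)^{-\alpha/2}|z|^{-d}{\bf 1}_{\{|z|>s\}}$ of $B(0,s)$ with pole at the origin. Then $\varphi$ is a probability density, and
\begin{equation}\label{e:phi}
\varphi(z)\le c(1+|z|)^{-d-\alpha};\qquad \varphi(z)\ge c|z|^{-d-\alpha}\quad\hbox{if $\alpha<2$ and $|z|\ge1$.}
\end{equation}
With $\varphi_r(z):=r^{-d}\varphi(z/r)$, (P3) gives
\begin{equation}\label{e:mean}
h_F(x)\le\int\varphi_r(y-x)h_F(y)\,dy,\qquad x\in\R^d,\ r>0,
\end{equation}
with equality if $d_F(x)>r$. For $f\ge0$, define
\[
\sM f(x,r):=r^\alpha\int\frac{f(y)}{(r+|y-x|)^{d+\alpha}}\,dy .
\]
Note that $\sM f(x,r)\asymp\sM f(x',r')$ when $r\asymp r'$ and $|x-x'|\le cr$.

\begin{lemma}\label{l:M}
For all $x\in\R^d$ and $r>0$ we have $\mu_F(B(x,r))\le c\,r^{d-\alpha}\sM h_F(x,r)$. If $\alpha<2$ and $d_F(x)\ge r$, then $h_F(x)\ge c\,\sM h_F(x,r)$.
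\end{lemma}

\pf
Take a smooth $f$ with ${\bf 1}_{B(0,1)}\le f\le{\bf 1}_{B(0,2)}$. Then $\Delta^{\alpha/2}f$ has integral zero and is bounded in modulus by $c(1+|z|)^{-d-\alpha}$. Testing the identity $\Delta^{\alpha/2}h_F=c\mu_F$ against $f((\cdot-x)/r)$ gives the first claim.

For the second, equality in \eqref{e:mean} with radius $r/2$, together with \eqref{e:phi}, bounds the part of $\sM h_F(x,r)$ over $\{|y-x|\ge r/2\}$ by $ch_F(x)$. Harnack's inequality bounds the remaining part in the same way.
\qed

\begin{lemma}\label{l:energy}
Suppose that $a>d-\alpha$. Let $\eta$ be a signed measure on a closed ball of radius $r$ such that $|\eta|(B(x,s))\le As^a$ for all $x$ and $s$. If $\eta(\R^d)=0$ or $d>\alpha$, then
\[
I(\eta)\le c(a)\,A\,|\eta|(\R^d)\,r^{a+\alpha-d}.
\]
\end{lemma}

\pf
For $x$ in the ball,
\[
\int\big|k(|x-y|)-k(2r)\big|\,|\eta|(dy)=\int_0^{2r}|\eta|(B(x,s))\,|k'(s)|\,ds\le c(a)Ar^{a+\alpha-d}.
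\]
If $\eta(\R^d)=0$, subtracting the constant $k(2r)$ from the kernel does not change $I(\eta)$. If $d>\alpha$, then $k(2r)|\eta|(\R^d)\le c(a)Ar^{a+\alpha-d}$ as well.
\qed

The next lemma is the source of the exponent $\alpha/2$ in Theorem \ref{t:eq}.

\begin{lemma}\label{l:ball}
Let $B=\overline B(z,r)$ and $a,b\ge0$. Suppose that $h_F\le a$ on $B$ and that $h_F(y)\le b(1+|y-z|/r)^{\alpha/2}$ on $\R^d$. Then
\[
h_F(y)\le a+c\,b\,\big(d_B(y)/r\big)^{\alpha/2},\qquad y\in\R^d.
\]
\end{lemma}

\pf
We use only the inequality in (P3), so we may assume that $z=0$ and $r=1$. The claim is clear unless $1<|y|<2$. Let $V:=\{1<|w|<3\}$. Then $\E_y[\tau_V]\le c\delta_V(y)^{\alpha/2}$; this is elementary for $\alpha=2$, and follows by integrating the estimates of \cite{CKS} for $\alpha<2$.

Choose a smooth $f\ge0$ that vanishes on $B(0,2)$ and equals $(1+|w|)^{\alpha/2}$ for $|w|\ge3$. Then $\Delta^{\alpha/2}f$ is bounded on $V$, and $h_F\le a+bf$ on $V^c$. By (P3) and Dynkin's formula, applied to compactly supported truncations of $f$,
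\[
h_F(y)\le a+b\,\E_y[f(X_{\tau_V})]\le a+cb\,\E_y[\tau_V]\le a+cb(|y|-1)^{\alpha/2}.
\]
\qed

\section{Estimates for equilibrium measures}

Throughout this section we fix $\sigma\in(d-\alpha,d-\alpha/2)$ and put
\[
\gamma:=\sigma-d+\alpha\in(0,\alpha/2),\qquad \theta:=\sigma+\gamma .
\]

\begin{defn}
A tree is a sequence $\sT=(\sT_n)_{n\ge0}$, where $\sT_n$ is a finite nonempty set of closed balls of radius $2^{-n}$, $\sT_0=\{\overline B(0,1)\}$, and each ball of $\sT_{n+1}$ is contained in some ball of $\sT_n$. Its limit set and its cost are
\[
K(\sT):=\bigcap_{n\ge0}\bigcup_{B\in\sT_n}B,\qquad \sC(\sT):=\sum_{n\ge0}2^{-n\theta}\,\#\sT_n .
\]
\end{defn}

The balls of a generation may overlap, and their centers are arbitrary.

We first introduce the measures used for comparison. Fix a probability measure $\nu_0$ that satisfies \eqref{e:reg} on its support $E\subset B(0,1/8)$. Since $0<\sigma<d$, a product of $d$ Cantor measures will do. For a closed ball $B=\overline B(z,s)$ and $w\in B(0,3/8)$, let $\nu_{B,w}$ be the image of $\nu_0$ under $e\mapsto z+s(w+e)$. Its support lies in $\frac12B$, and
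\begin{equation}\label{e:nu}
\nu_{B,w}(B(x,u))\le c(u/s)^\sigma,\qquad x\in\R^d,\ u>0.
\end{equation}

\begin{lemma}\label{l:attach}
Let $\sT$ be a tree, $B\in\sT_n$ and $w\in B(0,3/8)$. Let $B'\subset B$ be a closed ball of radius $2^{-j}$, $j\ge n$. Then one can add balls to $\sT$ to obtain a tree $\sT'$ with
\[
\supp\nu_{B',w}\subset K(\sT'),\qquad \sC(\sT')\le\sC(\sT)+c\,2^{-n\theta}.
\]
\end{lemma}

\pf
Let $z$ and $z'$ be the centers of $B$ and $B'$, so that $|z'-z|\le2^{-n}-2^{-j}$. For $n<i\le j$, add the ball of radius $2^{-i}$ centered at
\[
z+\frac{2^{-n}-2^{-i}}{2^{-n}-2^{-j}}\,(z'-z).
\]
These balls are nested, and they lead from $B$ to $B'$.

For $i>j$, add the balls of radius $2^{-i}$ centered at the points of a maximal $2^{-i-1}$-separated subset of $\supp\nu_{B',w}$. They cover this support, and there are at most $c2^{(i-j)\sigma}$ of them. If $i=j+1$, they lie in $B'$, because their centers lie in $\frac12B'$. If $i>j+1$, each center is within $2^{-i}$ of a center of the preceding generation, so each ball lies in a ball of that generation.

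The added cost is at most $c\sum_{i>n}2^{-i\theta}2^{(i-n)\sigma}\le c2^{-n\theta}$, since $\theta>\sigma$.
\qed

\begin{lemma}\label{l:exist}
The functional $W(K(\sT))+\sC(\sT)$ has a finite minimum over all trees.
\end{lemma}

\pf
Apply Lemma \ref{l:attach} to the tree of concentric balls $\overline B(0,2^{-n})$. By \eqref{e:nu}, the result has a limit set carrying a measure of finite energy, so the infimum is less than $\infty$. Also $W(K(\sT))\ge-\log2$ for every tree.

Let $(\sT^j)$ be a minimizing sequence, and let $\mu_j$ be the equilibrium measure of $K(\sT^j)$. For each $n$ the numbers $\#\sT_n^j$ are bounded. By a diagonal argument, we may assume that for each $n$ they are eventually constant and the centers of the balls converge. We may also assume that $\mu_j\to\mu$ weakly.

Inclusions between closed balls pass to the limit, so the limiting balls form a tree $\sT$. The measure $\mu$ is carried by each generation of $\sT$, and hence by $K(\sT)$. By (P1) and Fatou's lemma,
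\[
W(K(\sT))+\sC(\sT)\le I(\mu)+\sC(\sT)\le\liminf_{j\to\infty}\big(I(\mu_j)+\sC(\sT^j)\big).
\]
\qed

For the remainder of this section, $\sT$ is a minimizing tree, $\mu$ is the equilibrium measure of $K(\sT)$, and $K:=\supp\mu$. Then $\mu=\mu_K$ and $W(K)=W(K(\sT))$. We write $h:=h_K$.

For a closed ball $B$ of radius $s$, let $m_B$ be the average of $\int h\,d\nu_{B,w}$ over $w\in B(0,3/8)$. This is the integral of $h$ against a probability density on $B$ that equals $cs^{-d}$ on $\frac14B$. Hence
\begin{equation}\label{e:mB}
c\,s^{-d}\int_{\frac14B}h(y)\,dy\le m_B\le\sup_Bh .
\end{equation}
The next lemma expresses the fact that adding balls to $\sT$ does not pay.

\begin{lemma}\label{l:osc}
Let $N\ge1$ and $B\in\sT_n$. If $B',B''\subset B$ are closed balls with radii in $\{2^{-n},2^{-n-1},\dots,2^{-n-N}\}$, then
\[
|m_{B'}-m_{B''}|\le c(N)\,2^{-n\gamma}.
\]
\end{lemma}

\pf
Fix $w\in B(0,3/8)$ and let $\eta:=\nu_{B',w}-\nu_{B'',w}$. By \eqref{e:nu} and Lemma \ref{l:energy}, $I(\eta)\le c(N)2^{n(\sigma-\gamma)}$. Applying Lemma \ref{l:attach} twice, we obtain a tree $\sT'$ such that $K(\sT')\supset K\cup\supp\eta$ and $\sC(\sT')\le\sC(\sT)+c2^{-n\theta}$. By minimality and \eqref{e:signed}, for every $t\in\R$,
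\begin{align*}
W(K)\le W(K(\sT'))+c2^{-n\theta}&\le I(\mu+t\eta)+c2^{-n\theta}\\
&=W(K)-2t\int h\,d\eta+t^2I(\eta)+c2^{-n\theta}.
\end{align*}
The equality holds because $G\mu=W(K)-h$ and $\eta(\R^d)=0$. Taking $t=\pm2^{-n\sigma}$ gives $|\int h\,d\eta|\le c(N)2^{-n\gamma}$. It remains to average over $w$.
\qed

Lemma \ref{l:osc} controls $h$ only inside the balls of $\sT$, and a point of $K$ may lie on the boundaries of these balls at every scale. The following proposition overcomes this by using $\gamma<\alpha/2$.

\begin{prop}\label{p:upper}
There is a constant $c$ such that $h(y)\le c\,d_K(y)^\gamma$ and $\mu(B(y,r))\le cr^\sigma$ for all $y\in\R^d$ and $r>0$.
\end{prop}

\pf
By (P2), $h=0$ holds $\mu$-a.e., so the points $x\in K$ with $h(x)=0$ are dense in $K$. Fix such a point. No constant below depends on it.

Every generation has a ball containing $x$, and each such ball lies in a ball of the preceding generation. By K\"onig's lemma, there are balls $B_0\supset B_1\supset\cdots$ with $x\in B_n\in\sT_n$. Since $h$ is upper semicontinuous, \eqref{e:mB} gives $m_{B_n}\to0$. Summing Lemma \ref{l:osc} along the chain, we obtain $m_{B_n}\le c2^{-n\gamma}$.

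Let $M=2^N\ge8$, to be chosen later. Write $r:=2^{-n}$ and $B_n^*:=(1-1/M)B_n$. If $z\in B_n^*$, then $\overline B(z,r/M)\subset B_n$. So Lemma \ref{l:osc} and \eqref{e:mB} give
\begin{equation}\label{e:avg}
\int_{B(z,r/(4M))}h(y)\,dy\le c(M)\,r^{d+\gamma},\qquad z\in B_n^*.
\end{equation}

For $\eps>0$, let
\[
A:=\sup_{y\in\R^d}\frac{h(y)}{(|y-x|+\eps)^\gamma},
\]
which is finite by \eqref{e:growth}. We will bound $A$ independently of $\eps$. Take $y\in\R^d$ and put $u:=|y-x|+\eps$. If $u>1/M$, then $h(y)\le c(M)u^\gamma$ by \eqref{e:growth}.

Suppose that $u\le1/M$, and choose $n$ so that $r/2<Mu\le r$. In particular $\eps\le r$. For $z\in B_n^*$, apply \eqref{e:mean} at $z$ with radius $r/M^2$. We use \eqref{e:avg} on $B(z,r/(4M))$. Outside this ball we use \eqref{e:phi} and $h(z+w)\le A(|w|+3r)^\gamma$. This gives
\begin{align*}
h(z)&\le c(M)r^\gamma+cA\Big(\frac r{M^2}\Big)^\alpha\int_{|w|\ge r/(4M)}\frac{(|w|+3r)^\gamma}{|w|^{d+\alpha}}\,dw\\
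&\le c(M)r^\gamma+cM^{-\alpha}Ar^\gamma,\qquad z\in B_n^*.
\end{align*}
If $z_n$ is the center of $B_n$, we also have $h(w)\le cAr^\gamma(1+|w-z_n|/r)^{\alpha/2}$ for all $w$. The radius of $B_n^*$ lies between $r/2$ and $r$, and $\dist(y,B_n^*)\le2r/M$. Therefore Lemma \ref{l:ball}, applied to $B_n^*$, yields
\[
h(y)\le c(M)r^\gamma+cM^{-\alpha/2}Ar^\gamma\le\big(c(M)+c_1M^{\gamma-\alpha/2}A\big)u^\gamma ,
\]
where $c_1$ does not depend on $M$.

Since $\gamma<\alpha/2$, we can fix $M$ so that $c_1M^{\gamma-\alpha/2}\le1/2$. Taking the supremum over $y$ gives $A\le c(M)+A/2$. Letting $\eps\to0$, we find that $h(y)\le c|y-x|^\gamma$ for all $y$. As the points $x$ are dense in $K$, the first claim follows.

The first claim implies $\sM h(x,r)\le cr^\gamma$ for all $x\in K$ and $r>0$. By Lemma \ref{l:M}, $\mu(B(x,r))\le cr^\sigma$ for $x\in K$. Doubling the radius extends this to all centers.
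\qed

Next, we use the fact that removing balls from $\sT$ does not pay either.

\begin{prop}\label{p:lower}
There is a constant $c_0\in(0,1]$ such that $\mu(B)\ge c_02^{-n\sigma}$ for all $n\ge0$ and $B\in\sT_n$.
\end{prop}

\pf
We argue by induction; the case $n=0$ holds for every $c_0\le1$. Suppose that the claim holds for $n$ and that some $B'\in\sT_{n+1}$ satisfies
\[
m:=\mu(B')<c_02^{-(n+1)\sigma}.
\]
Choose $B\in\sT_n$ containing $B'$. By the induction hypothesis, $m':=\mu(B\setminus B')>(2^\sigma-1)m$. Define
\[
\eta:=\frac m{m'}\,\mu|_{B\setminus B'}-\mu|_{B'} .
\]
Then $\eta(\R^d)=0$, $|\eta|(\R^d)=2m$ and $|\eta|\le c\mu$. Moreover, $\mu+\eta$ is a probability measure carried by $K\setminus B'$. Since $G\mu$ is constant on $K$, Lemma \ref{l:energy} and Proposition \ref{p:upper} give
\[
I(\mu+\eta)=W(K)+I(\eta)\le W(K)+c_1m2^{-n\gamma}\le W(K)+c_1c_02^{-n\theta},
\]
where $c_1$ does not depend on $c_0$.

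Remove $B'$ from $\sT_{n+1}$. In each later generation in turn, remove the balls that lie in no remaining ball of the preceding generation. Every removed ball is contained in $B'$. So each point of the nonempty set $K\setminus B'$ is still covered in every generation. The remaining balls therefore form a tree $\sT'$ with $K(\sT')\supset K\setminus B'$ and $\sC(\sT')\le\sC(\sT)-2^{-(n+1)\theta}$. Thus
\[
W(K(\sT'))+\sC(\sT')\le W(K)+\sC(\sT)+(c_1c_0-2^{-\theta})2^{-n\theta}.
\]
If $c_0$ is chosen so that $c_1c_0<2^{-\theta}$, this contradicts the minimality of $\sT$.
\qed

\noindent{\bf Proof of Theorem \ref{t:eq}}.
The upper bound in \eqref{e:reg} is contained in Proposition \ref{p:upper}. For $x\in K$ and $r\le1$, choose $n$ with $2^{1-n}<r\le2^{2-n}$. A ball of $\sT_n$ containing $x$ lies in $B(x,r)$, so Proposition \ref{p:lower} gives the lower bound.
\qed

\noindent{\bf Proof of Corollary \ref{c:harm}}.
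For the first claim, apply Theorem \ref{t:eq} with $\alpha=2$. For the second, apply it in $\R^{d-1}$ with $\alpha=1$, and regard $K$ as a subset of $\R^{d-1}\times\{0\}$. The kernel $k$ is then the Newtonian kernel of $\R^d$, or the logarithmic kernel if $d=2$.

In both cases, the classical equilibrium measure of $K$ in $\R^d$ is comparable to $\sH^\sigma|_K$. This measure is a constant multiple of the average of $\omega_K^y$ over $y$ in a large sphere; see \cite{PS}. Since $\sigma<d-1$, the complement of $K$ is connected. By Harnack's inequality, the average is comparable to $\omega_K^x$ for each $x\notin K$.
\qed

For Theorem \ref{t:main} we also need a pointwise lower bound on $h$.

\begin{prop}\label{p:hK}
If $\alpha<2$ and $d>\alpha$, then $h_K\asymp d_K^\gamma\wedge1$ on $\R^d$.
\end{prop}

\pf
The upper bound follows from Proposition \ref{p:upper} and $h_K\le W(K)$. Let $r:=d_K(x)>0$, and choose $\xi\in K$ with $|x-\xi|=r$. By Lemma \ref{l:M},
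\[
h_K(x)\ge c\,\sM h_K(x,r)\ge c\,\sM h_K(\xi,r)\ge c\,r^{\alpha-d}\mu(B(\xi,r)).
\]
For $r\le1$ this is at least $cr^\gamma$. On $\{d_K\ge1\}$ the function $h_K$ is positive and continuous, and it tends to $W(K)>0$ at infinity.
\qed

\section{Estimates for hitting probabilities}

From now on, $\alpha<2$ and $d>\alpha$. Let $K$, $\sigma$ and $\gamma$ be as in Section 3. In this section we add balls to $K$ in such a way that the decay rate becomes exactly $\alpha/2$.

For a compact set $F$ with $W(F)<\infty$, put
\[
\Capa(F):=1/W(F),\qquad \nu_F:=\mu_F/W(F),\qquad v_F:=h_F/W(F)=1-G\nu_F .
\]
Then $v_F(x)$ is the probability that $X$, started from $x$, avoids $F$ at all positive times \cite[Chapter VI]{BG}. In particular, $v_F$ decreases when $F$ increases, and it vanishes on every closed ball contained in $F$. Optimizing over the total mass shows that
\begin{equation}\label{e:cap}
\Capa(F)=\max\big\{2\nu(F)-I(\nu):\ \nu\ge0,\ \supp\nu\subset F\big\},
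\end{equation}
and the maximum is attained at $\nu_F$.

Let $\eps\in(0,1/100]$ be a constant depending only on $d$ and $\alpha$; it will be fixed in the proof of Lemma \ref{l:vup}. Among the balls $B(z,4\eps d_K(z))$ with $0<d_K(z)\le1$, choose a maximal disjoint family. Denote the centers by $z_i$, $i\in{\mathbb N}$, and put
\[
r_i:=\eps d_K(z_i),\qquad B_i:=\overline B(z_i,r_i).
\]
These balls accumulate only on $K$, and $\sum_ir_i^d<\infty$. For $S\subset{\mathbb N}$, the set $F_S:=K\cup\bigcup_{i\in S}B_i$ is compact. We maximize
\[
\Capa(F_S)-\sum_{i\in S}r_i^d
\]
over $S$ in the compact space $\{0,1\}^{\mathbb N}$. The sum is continuous in $S$. The capacity is upper semicontinuous, because the compact sets $F_S\cup\bigcup_{i>N}B_i$ decrease to $F_S$ as $N\to\infty$. So a maximizer $S$ exists. We write $F:=F_S$, $\nu:=\nu_F$ and $v:=v_F$.

\begin{lemma}\label{l:opt}
There is a constant $c$, depending only on $d$ and $\alpha$, such that
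\[
\int_{B_i}v(y)\,dy\le c\,r_i^{d+\alpha/2}\quad\hbox{for all }i,\qquad\quad I(\nu|_{B_i})\ge r_i^d\quad\hbox{for all }i\in S.
\]
\end{lemma}

\pf
If $i\in S$, then $v=0$ on $B_i$. Suppose that $i\notin S$. Let $\lambda$ be the uniform probability measure on $B_i$, so that $I(\lambda)=cr_i^{\alpha-d}$. By maximality and \eqref{e:cap} with the measure $\nu+t\lambda$,
\[
r_i^d\ge\Capa(F\cup B_i)-\Capa(F)\ge2t\int v\,d\lambda-t^2I(\lambda),\qquad t>0.
\]
Taking $t=r_i^{d-\alpha/2}$ gives the first claim. If $i\in S$, then maximality and \eqref{e:cap} with the measure $\nu-\nu|_{B_i}$ give
\[
\Capa(F)-r_i^d\ge\Capa(F\setminus B_i)\ge\Capa(F)-I(\nu|_{B_i}).
\]
\qed

\begin{lemma}\label{l:vup}
For a suitable $\eps$, we have $v\le c\,d_F^{\alpha/2}$ on $\R^d$.
\end{lemma}

\pf
For $b>0$, let $A:=\sup_x v(x)/(d_K(x)+b)^{\alpha/2}<\infty$. On $K$ we have $v\le v_K=0$, and on $\{d_K>1\}$ the quotient is at most $1$.

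Suppose that $0<d_K(x)\le1$, and put $s:=\eps d_K(x)$. By maximality of the disjoint family, $B(x,4s)$ meets some $B(z_i,4r_i)$. Then $|s-r_i|\le4\eps(s+r_i)$, so $0.9s\le r_i\le1.1s$ and $B_i\subset B(x,10s)$. By \eqref{e:phi}, there are $c_1,c_2>0$, depending only on $d$ and $\alpha$, such that
\[
\int_{B_i}\varphi_{s/2}(y-x)\,dy\ge c_1,\qquad \int\varphi_{s/2}(w)|w|^{\alpha/2}dw=c_2s^{\alpha/2}.
\]
We apply \eqref{e:mean} with radius $s/2$. On $B_i$ we use Lemma \ref{l:opt}. Outside $B_i$ we use $v(y)\le A(d_K(x)+b)^{\alpha/2}+A|y-x|^{\alpha/2}$. This gives
\[
v(x)\le c_3s^{\alpha/2}+A\big(1-c_1+c_2\eps^{\alpha/2}\big)(d_K(x)+b)^{\alpha/2}.
\]
Fix $\eps$ so that $c_2\eps^{\alpha/2}\le c_1/2$. Then $A\le\max\{1,2c_3/c_1\}$, and letting $b\to0$ yields $v\le cd_K^{\alpha/2}$.

For $i\in S$, it follows that $v(y)\le cr_i^{\alpha/2}(1+|y-z_i|/r_i)^{\alpha/2}$ on $\R^d$, while $v=0$ on $B_i$. By Lemma \ref{l:ball}, $v\le cd_{B_i}^{\alpha/2}$. Taking the infimum of these bounds proves the lemma.
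\qed

In particular, $v$ is continuous on $\R^d$.

\begin{thm}\label{t:v}
We have $h_F\asymp d_F^{\alpha/2}\wedge1$ on $\R^d$.
\end{thm}

\pf
It remains to bound $v$ from below. We first do this near the balls $B_i$, $i\in S$.

By Lemmas \ref{l:M} and \ref{l:vup}, $\nu(B(x,r))\le cr^{d-\alpha/2}$ for all $x$ and $r$. So Lemmas \ref{l:opt} and \ref{l:energy} give $r_i^d\le c\,\nu(B_i)r_i^{\alpha/2}$. By Lemma \ref{l:M}, $\sM v(z_i,r_i)\ge cr_i^{\alpha/2}$. Since $F\cap B(z_i,4r_i)=B_i$, the second part of Lemma \ref{l:M} now shows that
\begin{equation}\label{e:ann}
v(y)\ge c\,r_i^{\alpha/2}\qquad\hbox{if }\ \tfrac54r_i\le|y-z_i|\le3r_i .
\end{equation}

Suppose that $r_i<|y-z_i|<\frac54r_i$. Let $V$ be the open ball of radius $r_i/2$ that is externally tangent to $B_i$ and has its center on the ray from $z_i$ through $y$. Then $V\subset2B_i\setminus F$ and $\delta_V(y)=d_F(y)$. By (P3) and continuity, $v(y)=\E_y[v(X_{\tau_V})]$. The Poisson kernel of $V$ with pole at $y$ is at least $c(\delta_V(y)/r_i)^{\alpha/2}r_i^{-d}$ on $3B_i\setminus2B_i$. Together with \eqref{e:ann}, this proves that
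\begin{equation}\label{e:near}
v\ge c\,d_F^{\alpha/2}\qquad\hbox{on }2B_i,\quad i\in S.
\end{equation}

It remains to treat the open set $\Omega:=\R^d\setminus(K\cup\bigcup_{i\in S}2B_i)$. Let $w:=h_K^{\alpha/(2\gamma)}$. By Proposition \ref{p:hK}, $w\asymp d_K^{\alpha/2}\wedge1$. Since $\alpha/(2\gamma)>1$ and $\Delta^{\alpha/2}h_K=0$ off $K$, convexity gives $\Delta^{\alpha/2}w\ge0$ off $K$. For a constant $N>0$, define
\[
\wt w:=w+\sum_{i\in S}\Big(N\,{\bf 1}_{\frac32B_i\setminus\frac54B_i}-{\bf 1}_{\frac54B_i}\Big)w .
\]
For $x\in\Omega$, the function $y\mapsto w(y)|x-y|^{-d-\alpha}$ varies by a bounded factor on $\frac32B_i$, uniformly in $x$ and $i\in S$. So, for $N$ large, each term of the sum makes a nonnegative contribution to $\Delta^{\alpha/2}\wt w(x)$. Hence $\Delta^{\alpha/2}\wt w\ge0$ in $\Omega$.

The function $\wt w$ vanishes on $K$ and on $\frac54B_i$, and it is at most $cr_i^{\alpha/2}$ on $2B_i$. Also $\wt w$ is bounded, and $v\to1$ at infinity. By \eqref{e:ann}, there is $c_1$ such that $g:=\wt w-c_1v\le0$ on $\Omega^c$ and near infinity.

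On $\overline\Omega$ we have $g=w-c_1v$, which is continuous. If $g$ were positive somewhere, it would attain a positive global maximum at a point of $\Omega$. There $\Delta^{\alpha/2}g<0$, which contradicts $\Delta^{\alpha/2}g=\Delta^{\alpha/2}\wt w\ge0$. Thus $c_1v\ge w\ge c(d_F^{\alpha/2}\wedge1)$ in $\Omega$. With \eqref{e:near}, this completes the proof.
\qed

We call an open set $D$ {\it fat} if there is $a_0\in(0,1)$ such that $D\cap B(x,r)$ contains a ball of radius $a_0r$ whenever $x\in D$ and $0<r\le1$.

\begin{lemma}\label{l:fat}
The sets $\R^d\setminus K$ and $\R^d\setminus F$ are fat, and the boundary of $\R^d\setminus F$ is $K\cup\bigcup_{i\in S}\partial B_i$.
\end{lemma}

\pf
A ball of radius $r\le1$ contains $cN^d$ disjoint balls $B$ of radius $r/N$, for $N$ large. By \eqref{e:reg}, at most $cN^\sigma$ of the balls $\frac12B$ meet $K$. Since $\sigma<d$, there is $a>0$ such that every $B(x,r/2)$ with $r\le1$ contains a ball $B(z,2ar)$ disjoint from $K$. This proves the claim for $K$.

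Now let $x\notin F$. If $B(z,ar)$ does not meet $F$, we are done. Otherwise it meets some $B_i$ with $i\in S$, and then $r_i\ge\eps ar/2$. Since $x\notin B_i$, the ball $B(x,r/2)$ contains a point of $\partial B_i$. The open ball of radius $r_i\wedge(r/4)$ externally tangent to $B_i$ at that point lies in $B(x,r)\setminus F$.

Finally, $K$ has empty interior. The balls $B_i$ close to $K$ are small, and $2B_i\setminus B_i$ does not meet $F$. So every point of $K$ is a boundary point of $\R^d\setminus F$, and the last claim follows.
\qed

\section{Estimates for exit distributions}

In this section, $Y$ is any process satisfying \eqref{e:kappa}, and exit times refer to $Y$. We assume the following condition for some $\gamma\in(0,\alpha/2]$.

\begin{description}
\item{$({\rm H}_\gamma)$} $D$ is fat, $F:=D^c$ is compact with $W(F)<\infty$, and $h_F\asymp\delta_D^\gamma\wedge1$ on $\R^d$.
\end{description}

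Let $h$ be a constant multiple of $h_F$ with $0<h\le1/2$ in $D$. Put
\[
\sA f(x):=\lim_{\eps\downarrow0}\int_{|y-x|>\eps}(f(y)-f(x))J(x,y)\,dy .
\]
Dynkin's formula holds for $\sA$ and functions in $C_c^2(\R^d)$ by \cite[Proposition 2.2]{KK}. For $x\in D$, $r\le1$ and $U:=D\cap B(x,r)$, \cite[Lemma 2.3]{KK} gives
\begin{equation}\label{e:KK}
\P_x(Y_{\tau_U}\in D)\le c\,r^{-\alpha}\E_x[\tau_U].
\end{equation}
The L\'evy system formula gives $\P_z(|Y_{\tau_{B(x,r)}}-x|>2r)\ge cr^{-\alpha}\E_z[\tau_{B(x,r)}]$ for $z\in B(x,r)$. Therefore
\begin{equation}\label{e:ball}
\sup_z\E_z[\tau_{B(x,r)}]\le c\,r^\alpha .
\end{equation}

We first show that $h$ is nearly harmonic for $Y$. As usual, the error is absorbed by a barrier of slightly higher order. Here a power of $h$ serves this purpose.

\begin{lemma}\label{l:barrier}
There is $\delta_0\in(0,1]$ such that, for every bounded open set $U\subset\{0<\delta_D\le\delta_0\}$,
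\[
\E_x[h(Y_{\tau_U})]\asymp h(x),\qquad x\in U,
\]
with constants independent of $U$.
\end{lemma}

\pf
Fix $\rho_0$ with $\max\{\alpha-1,0\}<\rho_0<\alpha/2$. By \eqref{e:kappa}, $|\kappa(x,y)-\kappa(x,x)|\le c|x-y|^{\rho_0}$ for all $x,y$. Since $\gamma+\rho_0<\alpha$, we can choose $\beta>1$ such that $\beta\gamma<\gamma+\rho_0$ and $\beta\gamma+\rho_0<\alpha$.

Let $x\in D$ with $\delta:=\delta_D(x)\le1$, and let $(f,a)$ be $(h,\gamma)$ or $(h^\beta,\beta\gamma)$. Differentiating the Poisson formula for a ball gives $|\nabla h|\le ch/\delta_D$ in $D$. Hence $|f(y)-f(x)|\le c\delta^{a-1}|y-x|$ if $|y-x|<\delta/2$. If $|y-x|\ge\delta/2$, then $|f(y)-f(x)|\le c|y-x|^a$. It follows that
\begin{equation}\label{e:err}
\int|f(y)-f(x)|\,\frac{|\kappa(x,y)-\kappa(x,x)|}{|x-y|^{d+\alpha}}\,dy\le c\,\delta^{a+\rho_0-\alpha}.
\end{equation}
Since $\Delta^{\alpha/2}h(x)=0$, this gives $|\sA h(x)|\le c\delta^{\gamma+\rho_0-\alpha}$. For the same reason,
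\[
\Delta^{\alpha/2}h^\beta(x)=c\int\frac{h(y)^\beta-h(x)^\beta-\beta h(x)^{\beta-1}(h(y)-h(x))}{|x-y|^{d+\alpha}}\,dy .
\]
The numerator is nonnegative by convexity. On a ball of radius $c\delta$ around a boundary point nearest to $x$, we have $h(y)\le h(x)/2$, and there the numerator is at least $ch(x)^\beta$. Thus $\Delta^{\alpha/2}h^\beta(x)\ge c\delta^{\beta\gamma-\alpha}$.

By \eqref{e:err} and the choice of $\beta$, there is $\delta_0$ such that $\sA h^\beta\ge|\sA h|$ on $\{0<\delta_D\le\delta_0\}$. On this set the functions $h_\pm:=h\pm h^\beta$ satisfy $\sA h_+\ge0\ge\sA h_-$. Also $h_\pm\asymp h$, because $h\le1/2$.

Let $V_n:=\{\delta_U>1/n\}$. Each of $h_\pm$ is the sum of a function in $C_c^2(\R^d)$ and a bounded function that vanishes near $\overline{V_n}$. Apply Dynkin's formula to the first and the L\'evy system formula to the second. This gives
\[
h_+(x)\le\E_x[h_+(Y_{\tau_{V_n}})],\qquad h_-(x)\ge\E_x[h_-(Y_{\tau_{V_n}})].
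\]
By quasi-left-continuity, $Y_{\tau_{V_n}}\to Y_{\tau_U}$ a.s. Since $h_\pm$ are bounded and continuous, the lemma follows.
\qed

Put $r_0:=(\delta_0/2)\wedge(a_0/4)$. Suppose that $x\in D$ and $\delta_D(x)\le r\le r_0$, and let $U:=D\cap B(x,r)$. By fatness, there is a point $x_r$ such that
\[
B(x_r,4r)\subset D\cap B(x,4r/a_0).
\]
We have $\delta_D\ge3r$ on $B(x_r,r)$ and $\delta_D\le2r$ on $U$, so these two sets are disjoint. By the L\'evy system formula,
\begin{equation}\label{e:jump}
\P_x\big(\tau_U\le s,\ Y_{\tau_U}\in B(x_r,r)\big)\ge c\,r^{-\alpha}\E_x[\tau_U\wedge s],\qquad 0<s\le\infty .
\end{equation}

\begin{thm}\label{t:exit}
For $x\in D$ and $\delta_D(x)\le r\le r_0$,
\[
\E_x[\tau_{D\cap B(x,r)}]\asymp\delta_D(x)^\gamma r^{\alpha-\gamma}.
\]
\end{thm}

\pf
By Lemma \ref{l:barrier}, it suffices to show that $\E_x[h(Y_{\tau_U})]\asymp r^{\gamma-\alpha}\E_x[\tau_U]$. The lower bound follows from \eqref{e:jump}, because $h\ge cr^\gamma$ on $B(x_r,r)$.

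For the upper bound, note that $h\le cr^\gamma{\bf 1}_D$ on $B(x,2r)$ and $h(y)\le c|y-x|^\gamma$ elsewhere. By the L\'evy system formula and \eqref{e:KK},
\[
\E_x[h(Y_{\tau_U})]\le cr^\gamma\,\P_x(Y_{\tau_U}\in D)+c\,\E_x[\tau_U]\int_{|w|\ge2r}|w|^{\gamma-d-\alpha}dw\le c\,r^{\gamma-\alpha}\E_x[\tau_U].
\]
\qed

\section{Upper and lower bound estimates}

We use three more results of \cite{KK}, namely Lemma 3.1, Proposition 3.4 and Lemma 4.1 there. They hold in arbitrary open sets $D$. For $a>0$ and $t\le T$,
\begin{align}
&\P_z\big(\tau_{B(z,at^{1/\alpha})}>t\big)\ge c(a),\qquad z\in\R^d,\label{e:stay}\\
&p_D(t,z,w)\ge c(a)\,q(t,z,w)\qquad\hbox{if }\delta_D(z)\wedge\delta_D(w)\ge at^{1/\alpha}.\label{e:int}
\end{align}
Moreover, let $U_1,U_3\subset D$ be open sets at positive distance, and let $U_2:=D\setminus(U_1\cup U_3)$. Then, for $x\in U_1$ and $y\in U_3$,
\begin{equation}\label{e:three}
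p_D(t,x,y)\le\P_x(Y_{\tau_{U_1}}\in U_2)\sup_{s<t,\,z\in U_2}p(s,z,y)+\E_x[\tau_{U_1}]\sup_{U_1\times U_3}J .
\end{equation}

\begin{prop}\label{p:HK}
If $D$ satisfies $({\rm H}_\gamma)$, then $D$ has decay rate $\gamma$ for every $Y$ satisfying \eqref{e:kappa}.
\end{prop}

\pf
Fix $T>0$ and write $\Psi:=\Psi_\gamma$. Choose $\eps\in(0,1]$ such that $\eps T^{1/\alpha}\le r_0$ and $c\eps^\alpha\le1/6$, where $c$ is the constant in \eqref{e:ball}. For $t\le T$ and $x\in D$, put $r:=\eps t^{1/\alpha}$ and $U:=D\cap B(x,r)$.

We begin with the upper bound. By Theorem \ref{t:exit}, \eqref{e:ball} and \eqref{e:KK},
\begin{equation}\label{e:two}
\E_x[\tau_U]\le c\,t\,\Psi(t,x),\qquad \P_x(Y_{\tau_U}\in D)\le c\,\Psi(t,x).
\end{equation}
Hence $\P_x(\tau_D>t/2)\le\P_x(\tau_U>t/2)+\P_x(Y_{\tau_U}\in D)\le c\Psi(t,x)$. By the semigroup property and \eqref{e:free}, $p_D(t,x,y)\le c\Psi(t,x)t^{-d/\alpha}$.

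If $|x-y|\ge4t^{1/\alpha}$, we apply \eqref{e:three} with $U_1:=U$ and $U_3:=\{z\in D:|z-x|>|x-y|/2\}$. Here $\dist(U_1,U_3)\ge|x-y|/4$, and $|z-y|\ge|x-y|/2$ on $U_2$. So \eqref{e:two} gives $p_D(t,x,y)\le c\Psi(t,x)t|x-y|^{-d-\alpha}$.

Thus $p_D(t,x,y)\le c\Psi(t,x)p(t,x,y)$ in all cases. By symmetry and the semigroup property,
\[
p_D(t,x,y)\le c\,\Psi(t,x)\Psi(t,y)\int p(t/2,x,z)p(t/2,z,y)\,dz\le c\,\Psi(t,x)\Psi(t,y)q(t,x,y).
\]

For the lower bound, let $B_x:=B(x,r/2)$ if $\delta_D(x)>r$, and let $B_x:=B(x_r,2r)$ otherwise. In both cases $B_x\subset B(x,cr)$, and $\delta_D\ge r/2$ on $B_x$. We claim that
\begin{equation}\label{e:reach}
\int_{B_x}p_D(t/3,x,z)\,dz\ge c\,\Psi(t,x).
\end{equation}
In the first case this follows from \eqref{e:stay}. In the second, the Markov property and the choice of $\eps$ give
\[
\E_x[\tau_U]-\E_x[\tau_U\wedge(t/3)]\le\frac t6\,\P_x(\tau_U>t/3)\le\frac12\,\E_x[\tau_U].
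\]
By \eqref{e:jump} and Theorem \ref{t:exit}, the process therefore leaves $U$ by time $t/3$ and lands in $B(x_r,r)$ with probability at least $c\Psi(t,x)$. By \eqref{e:stay} and the strong Markov property, it then stays in $B_x$ for a further time $t/3$ with probability at least $c$. This proves \eqref{e:reach}.

For $(z,w)\in B_x\times B_y$, \eqref{e:int} gives $p_D(t/3,z,w)\ge cq(t,z,w)\ge cq(t,x,y)$. Using the semigroup property, and \eqref{e:reach} for both $x$ and $y$, we conclude that $p_D(t,x,y)\ge c\Psi(t,x)\Psi(t,y)q(t,x,y)$.
\qed

\noindent{\bf Proof of Theorem \ref{t:main}(2) and \ref{t:main}(3)}.
For (2), take the set $K$ of Section 3 with $\sigma=d-\alpha+\gamma$. It is $\sigma$-regular by Theorem \ref{t:eq}. By Proposition \ref{p:hK} and Lemma \ref{l:fat}, its complement satisfies $({\rm H}_\gamma)$.

For (3), take the set $F$ of Section 4 and let $D:=\R^d\setminus F$. By Theorem \ref{t:v} and Lemma \ref{l:fat}, $D$ satisfies $({\rm H}_{\alpha/2})$, and its boundary has the stated form.

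In both cases Proposition \ref{p:HK} applies. Neither set depends on $\kappa$.
\qed

\noindent{\bf Proof of Theorem \ref{t:main}(1)}.
Suppose that $D$ has decay rate $\gamma$ for $Y$, and fix $x_0\in D$. Let $B:=B(x_0,\delta_D(x_0))$ and choose $\xi\in\partial B\cap\partial D$. On the segment from $x_0$ to $\xi$ we have $\delta_B(x)=\delta_D(x)=|x-\xi|$. By \cite[Theorem 1.2(2)]{KK} for the ball $B$ and by \eqref{e:HK}, for $x$ on this segment near $\xi$,
\[
c\,|x-\xi|^{\alpha/2}\le p_B(1,x,x_0)\le p_D(1,x,x_0)\le c\,|x-\xi|^\gamma .
\]
Hence $\gamma\le\alpha/2$.

Next, let $x\in D$, $r\le1$ and $t:=r^\alpha$. Insert \eqref{e:HK} into the identity $p_D(2t,x,x)=\int_Dp_D(t,x,y)^2dy$ and cancel $\Psi_\gamma(t,x)^2$. For $N\ge1$, this gives
\[
c\,r^{-d}\le\int_D\Psi_\gamma(t,y)^2q(t,x,y)^2dy\le r^{-2d}\int_{B(x,Nr)}\Psi_\gamma(t,y)^2dy+c_1N^{-d-2\alpha}r^{-d}.
\]
So there are $N\ge1$ and $a\in(0,1]$, independent of $x$ and $r$, such that
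\begin{equation}\label{e:cork}
B(x,Nr)\ \hbox{ contains a point $y$ with }\ \delta_D(y)\ge ar .
\end{equation}

By the Markov property and Fubini's theorem, for $t\le1$,
\[
\int_1^2\!\!\int_Dp_D(s,x_0,y)\,\P_y(\tau_D\le t)\,dy\,ds=\int_1^2\P_{x_0}(s<\tau_D\le s+t)\,ds\le t .
\]
Integrating \eqref{e:HK} gives $\P_y(\tau_D>t)\le c\Psi_\gamma(t,y)$. So there is $b\in(0,1]$ such that $\P_y(\tau_D\le t)\ge1/2$ whenever $\delta_D(y)\le bt^{1/\alpha}$. Fix $R\ge1$. The lower bound in \eqref{e:HK} now yields
\begin{equation}\label{e:layer}
\int_{\{y\in B(0,2R):\,\delta_D(y)\le u\}}\delta_D(y)^\gamma\,dy\le c(R)\,u^\alpha,\qquad 0<u\le b .
\end{equation}

Suppose that $u:=(N+2)r\le b$, and consider $n$ disjoint balls of radius $u$ centered in $\partial D\cap B(0,R)$. By \eqref{e:cork}, each of them contains a ball of radius $ar/2$ on which $ar/2\le\delta_D\le u$. Thus \eqref{e:layer} gives $n\,u^{d+\gamma}\le c(R)u^\alpha$, that is, $n\le c(R)u^{-(d-\alpha+\gamma)}$. This is the required bound on the upper Minkowski dimension.
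\qed

\end{document}
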